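\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,left=30mm,right=30mm,top=36mm,bottom=36mm]{geometry}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fhi}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\reach}{\rightsquigarrow}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Convergence Rates for Isaacs Homogenization Problems]{Failure of First-Order Convergence in the Periodic Homogenization of Isaacs Equations}
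\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Periodic homogenization of the linear problem $A(x/\eps):D^2u_\eps=f$ has the optimal convergence rate $\mathcal O(\eps)$. We show that this rate does not extend to nonconvex fully nonlinear problems. In dimension $42$, and in every dimension $n\geq 60$, we construct a uniformly elliptic Isaacs equation with analytic periodic coefficients and constant right-hand side, on an analytic convex domain, whose homogenization error is at least $\eps^{1-\delta}$ for some $\delta>0$ and all small $\eps$. The homogenized solution is classical, and its Hessian can be taken H\"older continuous with any exponent below one. In the other direction, we prove the rate $\mathcal O(\eps)$ without convexity or differentiability of the operator whenever the homogenized solution lies in $W^{3,n}$. In the plane this gives the optimal rate for all uniformly elliptic operators with Lipschitz coefficients.
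\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the Isaacs equation with rapidly oscillating coefficients,
\begin{align}\label{I1}
F\left(D^2u_\eps,\frac{\cdot}{\eps}\right):=\inf_{\alpha\in\mathcal A}\sup_{\beta\in\mathcal B}\,A^{\alpha\beta}\left(\frac{\cdot}{\eps}\right):D^2u_\eps=f\quad\text{in }\Omega,
\end{align}
together with the boundary condition
\begin{align}\label{I2}
u_\eps=0\quad\text{on }\partial\Omega.
\end{align}
The domain $\Omega\subset\R^n$ is bounded and smooth, and the control sets $\mathcal A,\mathcal B$ are compact. The symmetric matrices $A^{\alpha\beta}$ are $\Z^n$-periodic, and they are elliptic and Lipschitz continuous uniformly in the controls.

By a theorem of Evans \cite{Eva92}, $u_\eps$ converges uniformly as $\eps\to0$ to the solution of
\begin{align}\label{I3}
\left\{\begin{aligned}\bar F(D^2u_0)&=f\quad\text{in }\Omega,\\ u_0&=0\quad\text{on }\partial\Omega,\end{aligned}\right.
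\end{align}
where $\bar F(M)$ is the unique constant for which the cell problem
\begin{align}\label{I4}
F(M+D^2\chi_M,\,\cdot\,)=\bar F(M)\quad\text{in }\R^n
\end{align}
has a periodic viscosity solution $\chi_M$. Numerical homogenization replaces \eqref{I1}, \eqref{I2} by a discretization of \eqref{I3}, so its accuracy is limited by the size of $u_\eps-u_0$. The two-scale ansatz $u_\eps\approx u_0+\eps^2\chi_{D^2u_0}(\cdot/\eps)$ suggests that
\begin{align}\label{I5}
\|u_\eps-u_0\|_{L^\infty(\Omega)}=\mathcal O(\eps).
\end{align}
Our aim is to decide whether \eqref{I5} holds for all Isaacs equations with smooth data.

For linear equations \eqref{I5} is classical \cite{AL89,BLP11}, and it is optimal already for $n=2$ \cite{GTY20,ST21}. Capdeboscq, Sprekeler and S\"uli \cite{CSS20} based a finite element scheme on corrector estimates for the linear problem, and named fully nonlinear problems as a goal for further work. Schemes for Hamilton--Jacobi--Bellman and Isaacs problems followed in \cite{GSS21,KS22}.

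Less is known about nonlinear error bounds. For convex operators, Camilli and Marchi \cite{CM09} obtained an algebraic rate from the Evans--Krylov theorem. Kim and Lee \cite{KL16} proved \eqref{I5}, and higher-order expansions, for smooth concave operators. Without convexity, algebraic rates with a small unspecified exponent go back to Caffarelli and Souganidis \cite{CS10}; see \cite{AS14} for random media. Recently, Sprekeler and Tran \cite{ST26} obtained a rate for Isaacs equations under a Cordes-type condition. To our knowledge, it was not known whether the loss in these exponents is real when the data are smooth.

Our main result, Theorem \ref{thm:main}, shows that some loss is unavoidable. For $n=42$ and for all $n\geq60$ there is a problem \eqref{I1}, \eqref{I2} with $f\equiv1$, analytic coefficients and an analytic convex domain such that
\begin{align*}
\|u_\eps-u_0\|_{L^\infty(\Omega)}\geq\eps^{1-\delta}
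\end{align*}
for some $\delta>0$ and all small $\eps$. The loss occurs in the interior of the domain, and it occurs although $u_0$ is a classical solution.

We complement this in Section 2 by showing that \eqref{I5} holds for every uniformly elliptic $F$ with Lipschitz coefficients as soon as $u_0\in W^{3,n}(\Omega)$; see Theorem \ref{thm:upper}. For $n=2$ this regularity is automatic, so $\mathcal O(\eps)$ is the optimal rate for planar Isaacs equations; see Theorem \ref{thm:plane}.

The counterexample is motivated by a formal computation. To first order, $u_\eps-u_0$ solves the linearized homogenized equation with a source of size $\eps|D^3u_0|$. The error should therefore be governed by the integral of $|D^3u_0|$ against the Green function of the linearized operator. We make this integral infinite. The difficulty is that the linearized operator is not at our disposal: it must annihilate all $n$ first derivatives of $u_0$.

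The first step is a finite-dimensional problem. A third-order tensor $T$ stands for $D^3u_0$, and a positive matrix $B$ stands for the linearized coefficient multiplied by the Green function. In Section 3 we construct a laminate of pairs with $B:T=0$ that reproduces its starting pair with an arbitrarily large gain in $|T|\,|B|$; see Theorem \ref{thm:amp}.

The second step, in Section 4, is to realize this laminate by smooth functions and to iterate it, with ellipticity constants that do not depend on the number of iterations; see Lemma \ref{lem:iter}.

The third step, in Section 5, is to read off the Isaacs operator from these functions and to bound the error from below with an explicit subsolution.

The use of laminates to build counterexamples in elliptic regularity comes from \cite{MS03,CFM05,AFS08}; see \cite{LST26} for a recent counterexample for linear nondivergence-form equations. The growth of a Hessian weighted by the Green function, which appears in Lemma \ref{lem:3d}, is inspired by the linear nonuniqueness examples of Nadirashvili \cite{Nad97} and Safonov \cite{Saf99}. The proof of Theorem \ref{thm:upper} uses a finite-scale Aleksandrov--Bakelman--Pucci argument in the spirit of \cite{CS09}.

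\section{Homogenization of Fully Nonlinear Problems}

\subsection{Framework}

We write $\Sym^n$ for the symmetric $n\times n$ matrices and $|M|$ for the operator norm. In this section $n\geq2$, $\Omega$ is a bounded $C^2$ domain, $f\in C^{0,1}(\bar\Omega)$, and $F:\Sym^n\times\R^n\to\R$ is any function such that
\begin{align}\label{ass}
\begin{cases}
F(M,\cdot)\text{ is $\Z^n$-periodic},\\
\lambda_0\tr N\leq F(M+N,y)-F(M,y)\leq\Lambda_0\tr N\quad\text{for }N\geq0,\\
|F(M,y)-F(M,y')|\leq C_F(1+|M|)\,|y-y'|,
\end{cases}
\end{align}
where $0<\lambda_0\leq\Lambda_0$. The operator in \eqref{I1} is an example. In this section, constants hidden in $\lesssim$ depend only on $F$ and $\Omega$. We write $v\in\calS(\eta)$ if $\mathcal M^-(D^2v)\leq\eta$ and $\mathcal M^+(D^2v)\geq-\eta$ in the viscosity sense, where $\mathcal M^\pm$ are the Pucci operators with constants $\lambda_0,\Lambda_0$.

We use the following standard facts.
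\begin{itemize}
\item[(a)] The comparison principle holds, and the Dirichlet problem has a unique viscosity solution \cite{IL90}. Consequently, if $F(D^2v_i,\cdot/\eps)=f_i$ with $f_i$ continuous, then $v_1-v_2\in\calS(\|f_1-f_2\|_{L^\infty})$.
\item[(b)] The cell problem \eqref{I4} defines a uniformly elliptic operator $\bar F$, and $u_\eps\to u_0$ uniformly \cite{Eva92}.
\item[(c)] If $0\leq v\in\calS(\eta)$ in $B_r(x)$, then $\sup_{B_{r/2}(x)}v\lesssim v(x)+r^2\eta$; see \cite[Theorem 4.3]{CC95}.
\end{itemize}
We normalize the correctors by $\chi_M(0)=0$. By (a) and (b), the periodic function $\chi_M-\chi_N$ belongs to $\calS(C|M-N|)$. Applying (c) around its minimum gives
\begin{align}\label{chilip}
\|\chi_M-\chi_N\|_{L^\infty(\R^n)}\lesssim|M-N|.
\end{align}

\subsection{A First-Order Error Bound}

\begin{theorem}[Error bound for $W^{3,n}$ solutions]\label{thm:upper}
Assume \eqref{ass} and $u_0\in W^{3,n}(\Omega)$. Then, for $\eps\in(0,1]$,
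\begin{align*}
\|u_\eps-u_0\|_{L^\infty(\Omega)}\lesssim\eps K,\qquad K:=1+\|f\|_{C^{0,1}(\bar\Omega)}+\|u_0\|_{W^{3,n}(\Omega)}.
\end{align*}
\end{theorem}

\begin{proof}
Let $\Omega_r:=\{x\in\Omega:\dist(x,\partial\Omega)\geq r\}$. For $x\in\Omega_\eps$, let $M(x)$ be the mean of $D^2u_0$ over $B_\eps(x)$, and set
\begin{align*}
e(x):=u_\eps(x)-u_0(x)-\eps^2\chi_{M(x)}(x/\eps).
\end{align*}
Since $|M(x)|\lesssim K/\eps$, the last term is $\lesssim\eps K$ by \eqref{chilip}. Exterior-ball barriers give $|u_\eps|+|u_0|\lesssim K\dist(\cdot,\partial\Omega)$. Hence it suffices to bound $e$, and $|e|\leq C_1\eps K$ on $\Omega_\eps\setminus\Omega_{3\eps}$ for some constant $C_1$.

For $x_0\in\Omega_{3\eps}$ put
\begin{align*}
\eta(x_0):=\|D^3u_0\|_{L^n(B_{2\eps}(x_0))}+\eps K.
\end{align*}
By Poincar\'e's inequality, the mean of $|D^2u_0-M(x_0)|$ over $B_{2\eps}(x_0)$ is $\lesssim\eta(x_0)$. Also, $\bar F(D^2u_0)=f$ almost everywhere. With the Sobolev embedding, we obtain a quadratic polynomial $q$ with Hessian $M(x_0)$ such that, on $B_\eps(x_0)$,
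\begin{align*}
\eps^{-2}|u_0-q|+|M-M(x_0)|+|\bar F(M(x_0))-f|\lesssim\eta(x_0).
\end{align*}
By (a) and \eqref{chilip}, the function $v:=u_\eps-q-\eps^2\chi_{M(x_0)}(\cdot/\eps)$ therefore satisfies
\begin{align}\label{local}
v\in\calS(C\eta(x_0)),\qquad|e-v|\lesssim\eps^2\eta(x_0)\qquad\text{in }B_\eps(x_0).
\end{align}

Extend $\tilde e:=(e-C_1\eps K)_+$ by zero to a continuous function on $\bar\Omega$, and suppose that $m:=\max\tilde e>0$. For $|p|<m/\operatorname{diam}\Omega$, the function $\tilde e(x)-p\cdot x$ attains its maximum at a point $x_p$ with $\tilde e(x_p)>0$. Thus $x_p\in\Omega_{3\eps}$, and $\ell_p(x):=e(x_p)+p\cdot(x-x_p)$ lies above $e$ on $\Omega_\eps$. Using \eqref{local} at $x_p$ and applying (c) to $\ell_p-v+C\eps^2\eta(x_p)$, we find
\begin{align*}
\ell_p-e\lesssim\eps^2\eta(x_p)\quad\text{in }B_{\eps/2}(x_p).
\end{align*}
Suppose that $|x_{p'}-x_p|\leq\eps/4$. The affine function $\ell_p-\ell_{p'}$ is nonnegative at $x_{p'}$, and it is at most $\ell_p-e$ on $B_{\eps/4}(x_{p'})$. It follows that $|p-p'|\lesssim\eps\eta(x_p)$.

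Choose a maximal $\eps/4$-separated family $(x_{p_j})_j$ among the points $x_p$. The ball of slopes is then covered by balls of radii $C\eps\eta(x_{p_j})$. The balls $B_{2\eps}(x_{p_j})$ have bounded overlap, so
\begin{align*}
m^n\lesssim\sum_j\eps^n\eta(x_{p_j})^n\lesssim\eps^nK^n.
\end{align*}
The same argument applies to $-e$.
\end{proof}

\begin{theorem}[Optimal rate in the plane]\label{thm:plane}
Let $n=2$, let $\partial\Omega\in C^3$, and assume \eqref{ass}. Then $\|u_\eps-u_0\|_{L^\infty(\Omega)}=\mathcal O(\eps)$.
\end{theorem}

\begin{proof}
It suffices to show that $u_0\in H^3(\Omega)$. In the plane $u_0\in C^2(\bar\Omega)$, by Nirenberg's $C^{2,\alpha}$ estimate \cite{Nir53} together with \cite[Theorem 8.1]{CC95} and the boundary estimate of \cite{SiSi14}.

Near a boundary point, flatten $\partial\Omega$ by a $C^3$ diffeomorphism. The transformed solution $v$ satisfies an equation $G(D^2v,Dv,x)=0$ in a half-disc contained in $\{x_2>0\}$, with $G$ uniformly elliptic and locally Lipschitz. The difference quotients $v_h$ of $v$ in the direction $x_1$ are bounded in $C^1$ and vanish on the flat boundary. They satisfy $|A_h:D^2v_h|\leq C$ with measurable, uniformly elliptic $A_h$.

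For $n=2$ uniform ellipticity implies the Cordes condition. The $H^2$ estimate on convex domains \cite[Theorem 3]{SS13}, applied after a cut-off, thus bounds $v_h$ in $H^2$ on a smaller half-disc. Hence $\partial_{11}v,\partial_{12}v\in H^1$ there. By ellipticity, an increment of $\partial_{22}v$ is bounded by a constant times the increments of $\partial_{11}v$, $\partial_{12}v$ and $x$, so $\partial_{22}v\in H^1$ as well. The interior argument is the same.
\end{proof}

\subsection{Failure of the First-Order Rate}

The rest of the paper proves the following result.

\begin{theorem}[Loss of a power of $\eps$]\label{thm:main}
Let $n=42$ or $n\geq60$, and let $\varrho\in(0,1)$. There exist a bounded, uniformly convex, analytic domain $\Omega\subset\R^n$, compact control sets $\mathcal A,\mathcal B$, uniformly elliptic coefficients
\begin{align*}
A^{\alpha\beta}(y)=\frac{A_0^{\alpha\beta}}{1+c^{\alpha\beta}\cos(2\pi y_1)},\qquad\sup_{\alpha,\beta}|c^{\alpha\beta}|<1,
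\end{align*}
that are continuous in $(\alpha,\beta)$, and a number $\delta>0$ with the following property. For $f\equiv1$, the solution of \eqref{I3} belongs to $C^{2,\varrho}(\bar\Omega)$, and the solution of \eqref{I1}, \eqref{I2} satisfies
\begin{align*}
\|u_\eps-u_0\|_{L^\infty(\Omega)}\geq\eps^{1-\delta}\quad\text{for all sufficiently small }\eps>0.
\end{align*}
\end{theorem}

\section{Laminates of Third-Order Tensors}

\subsection{Splitting Trees}

A \emph{tensor} is a symmetric trilinear form $T$ on $\R^n$. We write $T[s]:=T(s,\cdot,\cdot)\in\Sym^n$, $\xi^3:=\xi\otimes\xi\otimes\xi$, and $T\circ D:=T(D\cdot,D\cdot,D\cdot)$. We call $T$ \emph{nondegenerate} if $T[s]\neq0$ for all $s\neq0$. For $B\in\Sym^n$, the \emph{drift} of the pair $(T,B)$ is the vector $B:T\in\R^n$ defined by
\begin{align*}
(B:T)\cdot s=B:T[s].
\end{align*}
If $T$ is nondegenerate, then the map $B\mapsto B:T$ is onto.

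\begin{definition}[Splitting tree]
A tree is a finite rooted binary tree whose nodes carry pairs $(T,B)$ with $B>0$, such that the children of a node $(T,B)$ have the form $(T+t_i\xi^3,B_i)$, $i=1,2$, with $\xi\neq0$ and
\begin{align}\label{split}
B_1+B_2=B,\qquad t_1B_1\xi\cdot\xi+t_2B_2\xi\cdot\xi=0.
\end{align}
It is admissible if every node has zero drift and every tensor on the segment between two siblings is nondegenerate.

We write $(T,B)\reach(T',B')$ if some admissible tree with root $(T,B)$ has a set of leaves $(T',p_iB')$ with $\sum_ip_i\geq1$. We call these leaves marked.
\end{definition}

By \eqref{split}, the drift of a node is the sum of the drifts of its children. Trees, admissibility and the relation $\reach$ are preserved by the maps
\begin{align}\label{inv}
(T,B)\mapsto(a\,T\circ D^{-1},\,b\,DBD^{\mathrm T}),\qquad a,b>0,\quad D\text{ invertible}.
\end{align}
In particular, $\reach$ is transitive, since scaled trees can be grafted onto leaves.

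If $0<B'<B$, then any pair $(T+t\xi^3,B')$ is a child of $(T,B)$, because \eqref{split} determines its sibling. We call this a \emph{step}; the case $t=0$ is allowed. If both pairs have drift orthogonal to a given vector, then so does the sibling.

\begin{lemma}[Steering]\label{lem:steer}
Let $n\geq3$, and let $V$ be either $\R^n$ or a line through the origin. Let $\calN_V$ be the set of tensors $T$ such that $T[s]$ is trace-free and nonzero for all $s\in V\setminus\{0\}$. For each compact $\mathcal K\subset\calN_V$ there is $c>0$ with the following property. For all $T,T'\in\mathcal K$ there is a tree with root $(T,I)$ and a leaf $(T',c'I)$, $c'\geq c$, all of whose drifts are orthogonal to $V$. If $V=\R^n$, this tree is admissible.
\end{lemma}

\begin{proof}
Fix a basis $\xi_1^3,\dots,\xi_J^3$ of the space of tensors. First let $T,T'$ lie in a small neighborhood of a point of $\calN_V$. Write $T'-T=\sum_jt_j\xi_j^3$ and $T_j:=T+\sum_{i\leq j}t_i\xi_i^3$. Let $A_j$ be the orthogonal projection of $I$ onto the space of matrices $A$ with $A:T_j\perp V$. As $s\mapsto T_j[s]$ is injective on $V$, this projection depends continuously on $T_j$. So $A_j$ is close to $I$, and $A_0=A_J=I$. The pairs $(T_j,2^{-j}A_j)$ form the required sequence of steps.

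The general case follows by compactness once we know that $\calN_V$ is connected. It is an open subset of the linear space $\{T:I:T\perp V\}$. For fixed $s\in V\setminus\{0\}$, the map $T\mapsto T[s]$ takes this space onto the trace-free matrices, since $\partial_s$ maps harmonic cubics onto harmonic quadratics. The complement of $\calN_V$ therefore has codimension at least $\frac{n(n+1)}2-1-(n-1)\geq2$.
\end{proof}

\subsection{A Tree in Three Dimensions}

Since $(3/2)^{11}>4^3$, we can fix $\mu\in(\frac16,\frac14)$ such that
\begin{align}\label{mu}
(6\mu)^{11}\mu^3>1.
\end{align}
The next tree has a gain, but it is not admissible: only one component of its drift stays small.

\begin{lemma}[Gain under one constraint]\label{lem:3d}
In $\R^3$, let $e:=(1,1,1)$ and $S_0:=D^3(z_1z_2z_3)$. There are $c,C>0$ such that, for every $k\geq1$, some tree with root $(0,I)$ has marked leaves $(6^kS_0,p_iI)$ with $\sum_ip_i\geq c\mu^k$, and the drifts $d$ of all its leaves satisfy
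\begin{align*}
\sum_{\mathrm{leaves}}|d\cdot e|\leq C,\qquad\sum_{\mathrm{leaves}}|d|\leq C(6\mu)^k.
\end{align*}
\end{lemma}

\begin{proof}
Let $(a\,|\,b)$ denote the pair $(\sum_ja_je_j^3,\diag b)$. Its drift satisfies $d\cdot e=a\cdot b$. Split $(1,-1,0\,|\,8,8,8)$ in the direction $e_3$ into the first entries of the two rows below, and continue along the rows:
\begin{align*}
(1,-1,-6\,|\,7,1,1)&\to(1,0,-6\,|\,6,1,1)\to(6,0,-6\,|\,1,1,1),\\
(1,-1,\tfrac67\,|\,1,7,7)&\to(1,-1,6\,|\,1,7,1)\to(0,-1,6\,|\,1,6,1)\\
&\to(0,-6,6\,|\,1,1,1).
\end{align*}
Every pair has $a\cdot b=0$. Each arrow changes one entry of $a$ and does not increase $b$. It becomes a step if we multiply $b$, at each arrow, by a further factor slightly below one.

Let $\Pi$ be the set of the six tensors $e_i^3-e_j^3$, $i\neq j$. Permutations of the coordinates fix $e$. For each $S\in\Pi$ we thus have a tree with root $(S,I)$, with all drifts orthogonal to $e$, and with two leaves $(6S_i,p_iI)$, where $S_i\in\Pi$ and $p_1+p_2=\mu$.

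Start from $(0,I)$ and reach $(e_1^3-e_2^3,\frac14I)$ in two steps. Then graft $k$ generations of scaled copies of the trees above. Finally, graft scaled copies of the trees from Lemma \ref{lem:steer}, with $V=\R e$, that lead from the elements of $\Pi$ to $S_0$.

Only the first two steps create leaves with $d\cdot e\neq0$. The leaves created in generation $j\leq k+1$ have total drift at most $C(6\mu)^j$, and $6\mu>1$.
\end{proof}

\subsection{Amplification}

We now cancel the drifts of many copies of this tree with the help of a small number of extra variables. Write
\begin{align}\label{dim}
n=3l+m,\qquad n<\tfrac12m(m+1),\qquad9l\geq11m.
\end{align}
For $n=42$, take $l=11$ and $m=9$. For $n\geq60$, take the least $m\equiv n\pmod3$ with $\frac12m(m+1)>n$. The last condition in \eqref{dim} reads $3n\geq14m$. It is immediate for $m\leq13$, and follows from $n\geq\frac12(m-3)(m-2)$ for $m\geq14$.

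Let $x=(x',x'')\in(\R^3)^l\times\R^m$, and let $P_0(x''):=\sum_{i<j<h}x_i''x_j''x_h''$. This cubic is harmonic, and $D^3P_0$ is nondegenerate on $\R^m$. The trace-free matrices in $\Sym^m$ form a space of dimension at least $n$. We can therefore choose harmonic quadratic forms $q_i$ such that, for
\begin{align*}
P(x):=P_0(x'')+\sum_{i=1}^{3l}x_i'\,q_i(x''),\qquad T_0:=D^3P,
\end{align*}
we have that
\begin{align}\label{block}
\text{the $x''x''$-block of $T_0[s]$ is trace-free and nonzero for all }s\neq0.
\end{align}
The $x'x'$-block of $T_0[s]$ vanishes. By \eqref{block}, there is a linear map $\Theta:\R^n\to\Sym^n$, with values supported in the $x''x''$-block, such that $\Theta(d):T_0=-d$.

\begin{theorem}[Amplification]\label{thm:amp}
For every $G\geq1$ there are $\lambda\geq1$ and $p>0$ such that
\begin{align*}
(T_0,I)\reach(\lambda T_0,pI),\qquad\lambda p\geq G.
\end{align*}
\end{theorem}

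\begin{proof}
Let $k$ be large, $\nu:=\mu^k$ and $g:=(6\mu)^k$. The constants $c,C$ below do not depend on $k$.

\emph{Step 1: Stretching.} Rotate $\R^3$ so that $e$ points along the first axis, and let $L:=\diag(g,1,1)$. Apply the map $(S,B)\mapsto(g^{-1}S\circ L,L^{-1}BL^{-1})$ to the tree of Lemma \ref{lem:3d}. A drift $d$ becomes $g^{-1}Ld$. The new tree has root $(0,L^{-2})$ and satisfies $\sum_{\mathrm{leaves}}|d|\leq C$. Its marked leaves have zero drift and can be written as $(S_*,p_iB_*)$, where
\begin{align*}
S_*=\nu^{-1}S_0\circ L,\qquad B_*=c'\nu L^{-2},\qquad c'\geq c,\qquad\sum_ip_i=1.
\end{align*}

\emph{Step 2: Cancelling the drifts.} Single out one of the $l$ factors $\R^3$, and let $(S',B')$ be a pair with zero drift on the other $l-1$ factors. We claim that
\begin{align}\label{lift}
(T_0+S',\,I_3\oplus B'\oplus I_m)\reach(T_0+S'+S_*,\,c\,(B_*\oplus B'\oplus I_m)).
\end{align}
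Give each leaf from Step 1 a weight $w>|\Theta(d)|$, where $d$ is its drift. We do this with $w=p_i$ on the marked leaves and $\sum w\leq C$. Give each inner node the sum of the weights of its children. Replace each node $(S,B)$, of drift $d$ and weight $w$, by
\begin{align*}
\big(T_0+S'+S,\ (B\oplus wB'\oplus wI_m)+\Theta(d)\big).
\end{align*}
Since $B$, $w$ and $d$ are additive, this is again a tree. All its drifts vanish by the choice of $\Theta$. By \eqref{block}, the sum of $T_0$ and any tensor in $x'$ is nondegenerate, so the tree is admissible. At the root $d=0$, $w\leq C$ and $L^{-2}\leq I_3$. The root is therefore reached from $(T_0+S',C(I_3\oplus B'\oplus I_m))$ by a step with $t=0$. This proves \eqref{lift}.

Apply \eqref{lift} to each factor in turn. Each diagonal block of the resulting matrix has zero drift separately, so a step with $t=0$ can decrease the blocks by different scalar factors. We obtain
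\begin{align*}
(T_0,I)\reach(T_0+S_*^{\oplus l},\,cD^2),\qquad D:=(\nu^{1/2}L^{-1})^{\oplus l}\oplus\nu^{1/6}I_m.
\end{align*}

\emph{Step 3: Return to $T_0$.} The tensor $\nu^{-1/2}(T_0+S_*^{\oplus l})\circ D$ is trace-free and equals
\begin{align*}
S_0^{\oplus l}\oplus D^3P_0+\mathcal O(\nu^{1/3}).
\end{align*}
For large $k$ it thus lies in a fixed compact subset of $\calN_{\R^n}$. Lemma \ref{lem:steer} and \eqref{inv} give
\begin{align}\label{round}
(T,I)\reach(\nu^{1/2}T\circ D^{-1},\,cD^2)
\end{align}
for $T=T_0$, and also for every $T$ obtained from $T_0$ by permuting the coordinates. Equivalently, \eqref{round} holds for $T=T_0$ with the diagonal entries of $D$ permuted arbitrarily.

The product of the $n$ cyclic permutations of $D$ is $(\det D)I$. Composing the corresponding relations gives $(T_0,I)\reach(\lambda T_0,pI)$ with
\begin{align*}
\lambda=\nu^{n/2}(\det D)^{-3},\qquad p=c\,(\det D)^2.
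\end{align*}
Since $\det D=\nu^{3l/2+m/6}g^{-l}$, we find from \eqref{dim} that
\begin{align*}
\lambda p=c\,\nu^{m/3}g^l\geq c\,\big((6\mu)^{11}\mu^3\big)^{km/9}.
\end{align*}
This tends to infinity with $k$, by \eqref{mu}. Finally $p\leq1$ by \eqref{split}, so $\lambda\geq1$.
\end{proof}

\section{Construction of the Homogenized Solution}

\subsection{Realization of a Splitting}

For $M\in\Sym^n$ let
\begin{align*}
\iota(M):=\min\{\lambda_{\max}(M),-\lambda_{\min}(M)\}.
\end{align*}
This function is $1$-Lipschitz, and it is positive exactly when $M$ is indefinite.

\begin{definition}[Hyperbolic functions and good pairs]
A function $u$ with $u-P\in C_c^\infty(\R^n)$ is hyperbolic if, for some $c>0$,
\begin{align*}
\iota(D^2u(x)-D^2u(z))\geq c\,|x-z|\qquad\forall\,x,z\in\R^n.
\end{align*}
For smooth $w$, the pair $(u,w)$ is good at $x$ if
\begin{align*}
\lambda_{\max}(D^2w(x)+D^3u(x)[s])>0\qquad\forall\,s\in\R^n.
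\end{align*}
\end{definition}

The cubic $P$ is hyperbolic, with constant $c_0:=\min_{|s|=1}\iota(T_0[s])>0$. A pair is good at $x$ whenever some $B>0$ satisfies $B:D^3u(x)=0$ and $B:D^2w(x)>0$.

\begin{lemma}[One splitting]\label{lem:real}
Let $(T,B)$ be a node of an admissible tree with children $(T_i,B_i)$, and let $\gamma_1,\gamma_2\geq0$. Let $O$ be bounded and open, and let $K\subset O$ be compact. Suppose that $u$ is hyperbolic, $w$ is smooth, and
\begin{align*}
D^3u=T,\qquad B:D^2w>-(\gamma_1+\gamma_2)\mathbf 1_K\qquad\text{in }O.
\end{align*}
Then $u$ and $w$ can be modified smoothly in a compact subset of $O$, with an arbitrarily small change of $D^2u$, so that the following holds. The function $u$ is hyperbolic. There are disjoint open sets $O_1,O_2\subset O$ and compact sets $K_i\subset O_i$ with
\begin{align*}
D^3u=T_i,\qquad B_i:D^2w>-\gamma_i\mathbf 1_{K_i}\qquad\text{in }O_i,
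\end{align*}
and $(u,w)$ is good on $O\setminus(K_1\cup K_2)$.
\end{lemma}

\begin{proof}
Write $T_i=T+t_i\xi^3$ and $\theta_i:=B_i\xi\cdot\xi/B\xi\cdot\xi$. For $\sigma\in[0,1]$ set
\begin{align*}
T(\sigma):=\sigma T_1+(1-\sigma)T_2,\qquad B(\sigma):=\sigma\frac{B_1}{\theta_1}+(1-\sigma)\frac{B_2}{\theta_2}.
\end{align*}
By \eqref{split}, $(T(\theta_1),B(\theta_1))=(T,B)$, and $B(\sigma)\xi\cdot\xi$ is constant. Hence $B(\sigma):T(\sigma)$ is affine in $\sigma$. It vanishes at both ends, so it vanishes identically. As $T(\sigma)$ is nondegenerate, there is $c>0$ with
\begin{align}\label{seg}
\iota(T(\sigma)[s])\geq c\,|s|\qquad\forall\,\sigma\in[0,1],\ s\in\R^n.
\end{align}

Choose an open set $O'$ with $K\subset O'\Subset O$. Choose cut-off functions $\zeta\in C_c^\infty(O)$ and $\zeta_1\in C_c^\infty(O')$, with values in $[0,1]$, such that $\zeta=1$ on $O'$ and $\zeta_1=1$ on $K$. For some $\vartheta\in(0,1)$,
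\begin{align*}
h:=B:D^2w+\vartheta(\gamma_1+\gamma_2)\zeta_1>0\quad\text{in }O.
\end{align*}
Let $\sigma_0:\R/\Z\to[0,1]$ be smooth with mean $\theta_1$, equal to $1$ on an open arc $I_1$ and to $0$ on an open arc $I_2$. We can take these arcs to contain closed arcs $J_i\subset I_i$ with lengths as close to $\theta_i$ as we wish. Then there is a smooth $\pi\geq0$ on $\R/\Z$, supported in $J_1\cup J_2$, with mean $\vartheta(\gamma_1+\gamma_2)$ and with $\pi\leq\gamma_i/\theta_i$ on $J_i$.

Put $\sigma(x,\tau):=\theta_1+\zeta(x)(\sigma_0(\tau)-\theta_1)$. Let $f_1(\tau)$ and $f_2(x,\tau)$ be the periodic solutions, with mean zero in $\tau$, of
\begin{align*}
f_1'''&=(t_1-t_2)(\sigma_0-\theta_1),\\
(B\xi\cdot\xi)\,\partial_\tau^2f_2&=h(x)-\zeta_1(x)\pi(\tau)-B(\sigma(x,\tau)):D^2w(x).
\end{align*}
Both right-hand sides have mean zero in $\tau$, and the second vanishes for $x\notin\supp\zeta$. For small $\ell>0$ and $\tau=\xi\cdot x/\ell$, define
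\begin{align*}
u_\ell:=u+\ell^3\zeta f_1(\tau),\qquad w_\ell:=w+\ell^2f_2(x,\tau).
\end{align*}
Then, in $O$,
\begin{align}\label{exp}
D^3u_\ell=T(\sigma)+\mathcal O(\ell),\qquad B(\sigma):D^2w_\ell=h-\zeta_1\pi+\mathcal O(\ell).
\end{align}
The error terms are supported in $\supp\zeta$, where $h$ has a positive minimum.

Let $O_i:=O'\cap\{\tau\in I_i\}$ and $K_i:=\supp\zeta_1\cap\{\tau\in J_i\}$. On $O_i$ we have $D^3u_\ell=T_i$ exactly, and $B(\sigma)=B_i/\theta_i$. This gives the claimed inequality for small $\ell$. By nondegeneracy, $B(\sigma)$ can be changed by $\mathcal O(\ell)$ on $\supp\zeta$ so that it annihilates $D^3u_\ell$. Since $D^2w_\ell$ is bounded there and $\zeta_1\pi=0$ off $K_1\cup K_2$, the pair is good on $O\setminus(K_1\cup K_2)$.

It remains to check hyperbolicity. We have $D^2u_\ell-D^2u=\mathcal O(\ell)$, which settles pairs with $|x-z|\geq\sqrt\ell$. Let $|x-z|<\sqrt\ell$. We may assume that one of the two points lies in $\supp\zeta$, so that the segment between them lies in $O$. Integrating \eqref{exp} along it gives
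\begin{align*}
D^2u_\ell(x)-D^2u_\ell(z)=(T(\bar\sigma)+\mathcal O(\ell))[x-z]
\end{align*}
for some $\bar\sigma\in[0,1]$, and \eqref{seg} applies.
\end{proof}

\subsection{A Finite Set of Patterns}

Let $Q:=(-1,1)^n$. To obtain a power of $\eps$, we need a construction that reproduces itself using only finitely many profiles. We fix these profiles first.

Let $\omega_0$ be smooth and $2\Z^n$-periodic, with $\Delta\omega_0=3$ outside $2\Z^n+\frac12Q$, and let $C_0:=\|D^2\omega_0\|_{L^\infty}$. The set
\begin{align}\label{Wset}
\{W'\in\Sym^n:\ \tr W'\geq-1,\ W'\leq(C_0+1)I\}
\end{align}
is compact. Hence there is a finite set $\mathcal W$ of matrices of trace at least $-2$ such that each $W'$ in \eqref{Wset} satisfies $W'\geq W+\frac1{2n}I$ for some $W\in\mathcal W$. Let $\omega_*$ be a smooth function equal to a large multiple of $|x|^{-n}$ for $|x|\geq\frac12$, and set
\begin{align*}
\calF:=\{\omega_*\}\cup\{\omega_0+\tfrac12Wx\cdot x:\ W\in\mathcal W\}.
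\end{align*}
For some $C_*>0$, every $\omega\in\calF$ satisfies
\begin{align}\label{prof}
\Delta\omega\geq1\ \text{ on }\bar Q\setminus\tfrac12Q,\qquad\Delta\omega>-C_*\ \text{ on }\bar Q.
\end{align}
We fix $\lambda$ and $p$ from Theorem \ref{thm:amp} with $\lambda p\geq8C_*$, and put $\eta_0:=c_0/32$.

\begin{lemma}[Patterns]\label{lem:pat}
For each $\omega\in\calF$ there are $\fhi\in C_c^\infty(\frac34Q)$ and $d>0$ such that $P+\fhi$ is hyperbolic, $|D^2\fhi|\leq\eta_0$, and the following holds. For all sufficiently small $\ell>0$, there are $\psi\in C_c^\infty(\frac34Q)$ and finitely many disjoint cubes $Q_i=x_i+\ell Q\subset\frac34Q$ such that
\begin{itemize}
\item[$(i)$] $D^3(P+\fhi)=\lambda T_0$ within distance $d$ of $\bigcup_iQ_i$;
\item[$(ii)$] the pair $(P+\fhi,\omega+\psi)$ is good on $\bar Q\setminus\bigcup_iQ_i$;
\item[$(iii)$] for each $i$ there are $s_i\in\R^n$, $\omega_i\in\calF$ and $\gamma_i\in(0,\lambda/8]$ with
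\begin{align*}
D^2(\omega+\psi)(x)+\lambda T_0[s_i]\geq\gamma_i\,D^2\omega_i\Big(\frac{x-x_i}{\ell}\Big)\qquad\forall\,x\in Q_i.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Take the tree of Theorem \ref{thm:amp}. Distribute the number $C_*$ among its marked leaves in proportion to their weights, assign zero to the other leaves, and sum upwards. Start from $(P,\omega)$, with $O=\frac34Q$ and $K=\frac12\bar Q$, and apply Lemma \ref{lem:real} at each inner node, using the assigned numbers as $\gamma_1,\gamma_2$. At an unmarked leaf the pair is good. Taking unions over the marked leaves, we obtain a hyperbolic function $u=P+\fhi$ with $|D^2\fhi|\leq\eta_0$, a function $w$, an open set $O\subset\frac34Q$ and a compact set $K\subset O$. The pair $(u,w)$ is good on $\bar Q\setminus K$, and
\begin{align*}
D^3u=\lambda T_0,\qquad\Delta w>-\gamma\mathbf 1_K\qquad\text{in }O,\qquad\gamma:=C_*/p\leq\lambda/8.
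\end{align*}

Choose $\zeta\in C_c^\infty(O)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $K$. Then $\Delta w+\gamma\zeta\geq c>0$ on $\supp\zeta$. Define $\psi$ by
\begin{align*}
\omega+\psi=w_\ell:=w+\gamma\ell^2\zeta\,\omega_0(\cdot/\ell),
\end{align*}
so that
\begin{align}\label{wl}
D^2w_\ell=D^2w+\gamma\zeta\,D^2\omega_0(\cdot/\ell)+\mathcal O(\ell).
\end{align}
A point at which $(u,w_\ell)$ is not good lies in $\supp\zeta$ and satisfies $\Delta w_\ell\leq0$. For small $\ell$, \eqref{wl} shows that such a point lies in $\ell(2\Z^n+\frac12Q)$, and that $\gamma\zeta\geq c'$ there, with $c'>0$ independent of $\ell$.

Let $Q_i$ be those cubes $x_i+\ell Q$, with $x_i\in2\ell\Z^n$, that contain such a point $z_i$. Then $(ii)$ holds, and $(i)$ holds with $2d=\dist(\supp\zeta,\partial O)$.

Put $\gamma_i:=\gamma\zeta(z_i)\geq c'$, and choose $s_i$ with $D^2w_\ell(z_i)+\lambda T_0[s_i]\leq0$. By \eqref{wl}, the matrix $W':=\gamma_i^{-1}(D^2w(z_i)+\lambda T_0[s_i])$ belongs to the set \eqref{Wset}. On $Q_i$,
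\begin{align*}
D^2w_\ell+\lambda T_0[s_i]=\gamma_i\big(W'+D^2\omega_0(\cdot/\ell)\big)+\mathcal O(\ell).
\end{align*}
For small $\ell$, the choice of $\mathcal W$ gives $(iii)$.
\end{proof}

For each $\omega\in\calF$ we now fix one pattern. If $c_\omega$ is the hyperbolicity constant of $P+\fhi$, we take $\ell$ so small that
\begin{align}\label{ell}
\lambda\ell^{1-\varrho}\leq\tfrac14,\qquad8\eta_0\lambda\ell\leq c_\omega d.
\end{align}

\subsection{Iteration}

Let $\kappa(\tau):=\cos(2\pi\tau)$ and $E:=e_1\otimes e_1$. Note that $x_1$ is one of the variables $x'$. For a constant $\Lambda\geq4$, to be chosen, let
\begin{align*}
\calP(M):=\max\{A:M\ \mid\ I\leq A\leq\Lambda I\}.
\end{align*}
This operator is monotone and positively homogeneous, and
\begin{align}\label{puc}
\calP(M)\geq\Lambda\lambda_{\max}(M)-n|M|\qquad\text{if }\lambda_{\max}(M)\geq0.
\end{align}

Let $b:=b_0x_2\zeta$, where $\zeta\in C_c^\infty(\frac34Q)$ equals one near $\frac12\bar Q$ and $b_0>0$ is small. For $\omega\in\calF$, set $\Phi_{\omega,0}:=0$ and $b_{\omega,0}:=b$. For $k\geq1$, use the pattern of $\omega$ and the local coordinates $X_i:=(x-x_i)/\ell$ to define
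\begin{align*}
\Phi_{\omega,k}:=\fhi+\sum_i\lambda\ell^3\,\Phi_{\omega_i,k-1}(X_i),\qquad b_{\omega,k}:=\sum_i\lambda\ell\,b_{\omega_i,k-1}(X_i).
\end{align*}
These functions lie in $C_c^\infty(\frac34Q)$. The function $P+\Phi_{\omega,k}$ will be a piece of the homogenized solution, and $b_{\omega,k}\kappa$ will be its corrector. The corrected Hessian is
\begin{align*}
M_{\omega,k}(x,\tau):=D^2(P+\Phi_{\omega,k})(x)+b_{\omega,k}(x)\kappa''(\tau)E.
\end{align*}
We write $\partial_s$ for the derivative in $x$ in the direction $s$.

\begin{lemma}[Uniform properties of the iteration]\label{lem:iter}
If $b_0$ is small and $\Lambda$ is large, there are $c_1,a_0,C>0$ such that the following holds for all $\omega\in\calF$ and $k\geq0$. We write $M=M_{\omega,k}$, $\Phi=\Phi_{\omega,k}$ and $b_k=b_{\omega,k}$.
\begin{itemize}
\item[$(i)$] $|M-D^2P|\leq2\eta_0$, and $[M(\cdot,\tau)-D^2P]_{C^{0,\varrho}}\leq C$ for all $\tau$.
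\item[$(ii)$] For all $x,z\in\R^n$ and all $\tau$, the matrix $N=M(x,\tau)-M(z,\tau)$ satisfies
\begin{align*}
\iota(N)\geq c_1\max\{|N|,|x-z|\}.
\end{align*}
\item[$(iii)$] For each $a\in[0,8^ka_0]$ there are smooth functions $\Psi(x)$ and $\Xi(x,\tau)$, compactly supported in $\frac34Q$ with respect to $x$ and $1$-periodic in $\tau$, such that
\begin{align*}
R:=D^2(a\omega+\Psi)+\kappa'\,(e_1\otimes Db_k+Db_k\otimes e_1)+\partial_\tau^2\Xi\,E
\end{align*}
satisfies
\begin{align}\label{key}
\calP(R+\partial_sM)\geq0\quad\text{on }\bar Q\times\R,\qquad\forall\,s\in\R^n.
\end{align}
Moreover, $\|\Phi\|_{C^4}+\|b_k\|_{C^3}+\|\Psi\|_{C^2}+\|\Xi\|_{C^2}\leq C^{k+1}$.
\end{itemize}
\end{lemma}

\beg{proof}
We argue by induction on $k$. For $k=0$, claims $(i)$ and $(ii)$ hold when $b_0$ is small. For $k\geq1$, write $M_i:=M_{\omega_i,k-1}$. Then
\begin{align*}
M=D^2(P+\fhi)+Z,\qquad Z:=\sum_i\lambda\ell\,(M_i-D^2P)(X_i,\tau),
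\end{align*}
and the $i$-th term of $Z$ is supported in $x_i+\frac34\ell Q$.

$(i)$ By \eqref{ell}, $|Z|\leq2\eta_0\lambda\ell\leq\eta_0$. Since the supports are disjoint,
\begin{align*}
[Z]_{C^{0,\varrho}}\leq2\lambda\ell^{1-\varrho}\max_i\,[M_i-D^2P]_{C^{0,\varrho}}\leq\tfrac12\max_i\,[M_i-D^2P]_{C^{0,\varrho}}.
\end{align*}
Both bounds follow.

$(ii)$ If $Z$ vanishes at both points, we use the hyperbolicity of $P+\fhi$ and the boundedness of its third derivatives. Otherwise we may assume that $x\in x_i+\frac34\ell Q$. There are three cases.
\begin{itemize}
\item If $z\in Q_i$, then $N=\lambda\ell\,(M_i(X_i(x),\tau)-M_i(X_i(z),\tau))$. Since $\lambda\geq1$, the induction hypothesis gives the claim with the same $c_1$.
\item If $z\notin Q_i$ and $|x-z|<d$, then $|x-z|\geq\ell/4$. Hence
\begin{align*}
|N-\lambda T_0[x-z]|\leq4\eta_0\lambda\ell\leq\tfrac12c_0\lambda|x-z|.
\end{align*}
\item If $|x-z|\geq d$, then $|Z(x,\tau)-Z(z,\tau)|\leq\frac12c_\omega|x-z|$ by \eqref{ell}, and we use the hyperbolicity of $P+\fhi$.
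\end{itemize}
Apart from the inductive case, we have found $\iota(N)\geq c|x-z|$ and $|N|\leq C|x-z|$ with constants that depend only on the finitely many patterns. This determines $c_1$.

$(iii)$ Let first $k=0$, take $\Psi=0$, and put $v:=Db-(\partial_1b)e_1$. Consider
\begin{align*}
A:=A_1+\Theta(A_1:T_0+\kappa''Db),\qquad A_1:=I+\kappa'\,(e_1\otimes v+v\otimes e_1).
\end{align*}
Then $A=I+\mathcal O(b_0)$ and $Ae_1=e_1+\kappa'v$, so $A:E=1$. Since $\partial_sM=T_0[s]+(\partial_sb)\kappa''E$, the choice of $\Theta$ gives $A:\partial_sM=0$. Furthermore,
\begin{align*}
A:R=a\,A:D^2\omega+2\kappa'\partial_1b+2(\kappa')^2|v|^2+\partial_\tau^2\Xi.
\end{align*}
Choose $\Xi$, with mean zero in $\tau$, so that the last three terms add up to their mean $4\pi^2|v|^2$. On $\bar Q\setminus\frac12Q$ we have $A:D^2\omega\geq0$ by \eqref{prof}, if $b_0$ is small. On $\frac12Q$ we have $|v|=b_0$. Hence $A:R\geq0$ on $\bar Q\times\R$ for $a\leq a_0$, with $a_0>0$ small. As $I\leq2A\leq4I$, this proves \eqref{key}.

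Now let $k\geq1$. Put $a_i:=a\gamma_i/\lambda\leq8^{k-1}a_0$. Let $\Psi_i,\Xi_i,R_i$ correspond to $(\omega_i,k-1,a_i)$, and define
\begin{align*}
\Psi&:=a\psi+\sum_i\lambda\ell^2\,\big(\Psi_i-a\,\partial_{s_i}\Phi_{\omega_i,k-1}\big)(X_i),\\
\Xi&:=\sum_i\lambda\,\big(\Xi_i-a\,\kappa\,\partial_{s_i}b_{\omega_i,k-1}\big)(X_i,\tau).
\end{align*}
On $Q_i$ we have $\partial_sM=\lambda(\partial_sM_i)(X_i,\tau)$ and $Db_k=\lambda(Db_{\omega_i,k-1})(X_i)$. Lemma \ref{lem:pat} $(iii)$ then yields the matrix inequality
\begin{align*}
R+\partial_sM\geq\lambda\,(R_i+\partial_{s-as_i}M_i)(X_i,\tau).
\end{align*}
So \eqref{key} holds on $Q_i$ by the induction hypothesis.

On the compact set $\bar Q\setminus\bigcup_iQ_i$,
\begin{align*}
R+\partial_sM=aD^2(\omega+\psi)+D^3(P+\fhi)[s].
\end{align*}
The largest eigenvalue of this matrix is positive whenever $a\geq0$ and $(a,s)\neq0$. For $a>0$ this is Lemma \ref{lem:pat} $(ii)$, and for $a=0$ it follows from hyperbolicity. By compactness and homogeneity in $(a,s)$, this eigenvalue is at least a fixed multiple of the norm of the matrix. Thus \eqref{puc} gives \eqref{key} for all $\Lambda$ above a threshold that depends only on the patterns.

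The bounds on the norms follow from the recursions, since these involve only finitely many patterns and $a\leq8^ka_0$.
\end{proof}

\section{The Counterexample}

We are now ready to prove Theorem \ref{thm:main}. Constants $c,C>0$ in this section are independent of $k$ and $\eps$.

\subsection{The Operator and the Homogenized Problem}

For $k\geq1$, choose cubes $Q^k=z_k+r_kQ$ with $r_k=r_02^{-k}$, such that the cubes $z_k+2r_kQ$ are disjoint and contained in $B_{1/2}$. With $X^k:=(x-z_k)/r_k$, define
\begin{align*}
u:=P+\sum_{k\geq1}r_k^3\,\Phi_{\omega_*,k}(X^k),\qquad\mathbf b:=\sum_{k\geq1}r_k\,b_{\omega_*,k}(X^k),
\end{align*}
and
\begin{align*}
\mathbf M(x,\tau):=D^2u(x)+\mathbf b(x)\kappa''(\tau)E.
\end{align*}
By Lemma \ref{lem:iter} $(i)$, we have $u\in C^{2,\varrho}_{\mathrm{loc}}(\R^n)$ and $\mathbf b$ is continuous. Outside $B_{1/2}$, $u=P$.

The inequality of Lemma \ref{lem:iter} $(ii)$ holds for $\mathbf M$, after decreasing $c_1$. For two points in the same cube $Q^k$ this follows by scaling. For any other two points $x,z$, each of them satisfies $|\mathbf M-D^2P|\leq8\eta_0|x-z|$, as in the second case of the proof of $(ii)$. We take $\Lambda\geq(n+1)/c_1$. Then \eqref{puc} gives
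\begin{align}\label{two}
\calP(\mathbf M(x,\tau)-\mathbf M(z,\tau))\geq|x-z|.
\end{align}
It follows that the operator
\begin{align*}
H(M,y):=\min_{z\in\bar B_2}\calP(M-\mathbf M(z,y_1))
\end{align*}
satisfies
\begin{align}\label{zero}
H(\mathbf M(x,y_1),y)=0\qquad\forall\,x\in\bar B_2,\ y\in\R^n.
\end{align}

We now bring $H$ into the form \eqref{I1}. Let $\rho$ be a large constant, let $\mathcal A:=\bar B_2$ and $\mathcal B:=\{\beta\in\Sym^n:I\leq\beta\leq\Lambda I\}$, and define
\begin{align*}
A^{\alpha\beta}(y):=\frac{\beta}{\beta:(\rho I+\mathbf M(\alpha,y_1))}.
\end{align*}
For large $\rho$, the denominators lie between two positive constants and the coefficients have the form stated in the theorem. Since
\begin{align*}
A^{\alpha\beta}(y):(M+\rho I)-1=\frac{\beta:(M-\mathbf M(\alpha,y_1))}{\beta:(\rho I+\mathbf M(\alpha,y_1))},
\end{align*}
we see that
\begin{align}\label{sign}
F(M+\rho I,y)-1\ \text{ has the same sign as }\ H(M,y).
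\end{align}

Let $q:=\frac\rho2(|x|^2-1)$ and $\Omega:=\{x\in B_2:P+q<0\}$. For large $\rho$, this is a uniformly convex analytic domain with $B_{3/4}\subset\Omega\Subset B_2$. By \eqref{zero} and \eqref{sign}, for each $x\in\Omega$ the function $y\mapsto\mathbf b(x)\kappa(y_1)$ solves the cell problem \eqref{I4} for $M=D^2(u+q)(x)$ with the constant $1$. Therefore
\begin{align*}
u_0=u+q\in C^{2,\varrho}(\bar\Omega)
\end{align*}
is the solution of \eqref{I3} with $f\equiv1$.

\subsection{The Lower Bound}

Let $X_*:=\frac78e_1$. By the definition of $\omega_*$, we can fix $\theta>0$ so small that $\tilde\omega:=\omega_*+\frac\theta2|x|^2$ satisfies
\begin{align}\label{gap}
c_2:=\tilde\omega(X_*)-\max_{\partial Q}\tilde\omega>0.
\end{align}
Given $k\geq1$, let $a:=8^ka_0$, and take $\Psi,\Xi,R$ from Lemma \ref{lem:iter} $(iii)$ with $\omega=\omega_*$. On $\bar Q^k$, with $\tau=x_1/\eps$, define
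\begin{align*}
U:=u+\eps r_k^2\,(a\tilde\omega+\Psi)(X^k)+\eps^2\,\mathbf b\,\kappa(\tau)+\eps^3\,\Xi(X^k,\tau).
\end{align*}
This function is smooth, and
\begin{align}\label{hess}
D^2U(x)=\mathbf M(x,\tau)+\eps\big(a\theta I+R(X^k,\tau)\big)+\mathcal O(C^k\eps^2).
\end{align}

We claim that there is $C_3>1$ such that
\begin{align}\label{sub}
H(D^2U,\cdot/\eps)>0\ \text{ in }Q^k\qquad\text{whenever }\eps\leq C_3^{-k}.
\end{align}
Let $x\in Q^k$ and $z\in\bar B_2$. By \eqref{two} and \eqref{hess}, there is a constant $C_2$ with
\begin{align*}
\calP(D^2U(x)-\mathbf M(z,\tau))\geq|x-z|-C_2^k\eps.
\end{align*}
This is positive if $|x-z|>C_2^k\eps$.

Otherwise $x-z=\eps s$ with $|s|\leq C_2^k$. If $C_3$ is large, then $z\in z_k+2r_kQ$. On this cube $\mathbf M$ is smooth, with second derivatives bounded by $C^k$. Taylor's formula gives
\begin{align*}
\mathbf M(x,\tau)-\mathbf M(z,\tau)=\eps\,(\partial_sM_{\omega_*,k})(X^k,\tau)+\mathcal O(C^k\eps^2).
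\end{align*}
We combine this with \eqref{hess} and \eqref{key}, and use that $\calP(N+tI)\geq\calP(N)+nt$ for $t\geq0$. For large $C_3$ we obtain
\begin{align*}
\calP(D^2U(x)-\mathbf M(z,\tau))\geq na\theta\eps-C^k\eps^2>0.
\end{align*}
This proves \eqref{sub}.

By \eqref{sign} and \eqref{sub}, $U+q$ is a smooth strict subsolution of \eqref{I1} in $Q^k$. Hence $U+q-u_\eps$ attains its maximum over $\bar Q^k$ on $\partial Q^k$. With $x_*:=z_k+r_kX_*$, this implies
\begin{align*}
(U-u)(x_*)-\max_{\partial Q^k}(U-u)\leq2\,\|u_\eps-u_0\|_{L^\infty(Q^k)}.
\end{align*}
The functions $\Psi$, $\mathbf b$ and $\Xi$ vanish at $x_*$ and on $\partial Q^k$. By \eqref{gap}, the left-hand side therefore equals $c_2\eps r_k^2a=c\,2^k\eps$.

For small $\eps$, take the largest $k$ with $\eps\leq C_3^{-k}$. We conclude that
\begin{align*}
\|u_\eps-u_0\|_{L^\infty(B_{1/2})}\geq c\,\eps^{1-\log2/\log C_3}.
\end{align*}
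Theorem \ref{thm:main} follows, with any positive $\delta<\log2/\log C_3$. \qed

\begin{remark}
The lower bound did not use the boundary condition \eqref{I2}. It holds for every viscosity solution of \eqref{I1} in $B_{1/2}$, so no change of the boundary data restores the first-order rate. By Theorem \ref{thm:upper}, the homogenized solution of the example does not belong to $W^{3,n}(\Omega)$.
\end{remark}

\section{Conclusion}

We have shown that the convergence rate $\mathcal O(\eps)$ of linear periodic homogenization fails for Isaacs equations. A power of $\eps$ can be lost even when the data are analytic, the coefficients oscillate in a single direction, and the homogenized solution is classical. A numerical scheme that approximates $u_\eps$ by the homogenized solution therefore cannot be first-order accurate in $\eps$ over the whole class of Isaacs problems.

On the positive side, we proved the first-order rate when $u_0\in W^{3,n}$, using only the Lipschitz dependence of the corrector on the Hessian. This gives the optimal rate in the plane for all operators satisfying \eqref{ass}.

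The exponent $\delta$ produced by the construction is not explicit, and the dimension has not been optimized. We do not know the least dimension in which \eqref{I5} fails, and in particular whether it fails for $n=3$. The optimal exponent in high dimensions also remains to be determined.

\end{document}
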